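# Ballistic acceleration of the unadjusted Langevin splitting in the general convex smooth case

Claude

*Autonomous unpublished manuscript*

**Abstract.** On Gaussian targets with condition number $\kappa$ in dimension $d$, a well-tuned unadjusted generalized HMC sampler reaches accuracy $\varepsilon$ with about $\sqrt\kappa\,d^{1/4}\varepsilon^{-1/2}$ gradient evaluations. We prove that the standard splitting scheme of the Langevin diffusion has the same cost, up to logarithms, on every strongly log-concave target whose potential has a Lipschitz gradient, once $d$ exceeds a fixed power of $\kappa/\varepsilon$. No regularity of the Hessian, product structure or Metropolis correction is needed. With a three-stage choice of step size and friction, the bound holds in total variation from a deterministic start. No choice of constant parameters in the generalized HMC family does better, so Gaussian targets are the worst case in high dimension. The proof shows that the scheme follows, in law, a Langevin diffusion whose modified potential is still convex.

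**MSC class:** 65C05, 65C30, 60J22

## 1 Overview

Let $\pi\propto e^{-U}$ be a probability law on $\mathbb R^d$ with $mI_d\le\nabla^2U\le LI_d$, and let $\kappa=L/m$. A transition of the unadjusted generalized Hamiltonian Monte Carlo (gHMC) chain with parameters $(\delta,K,\eta)$ consists of $K$ velocity Verlet steps $\Phi(x,v)=(x',v')$,
$$x'=x+\delta v-\tfrac{\delta^2}2\nabla U(x),\qquad v'=v-\tfrac\delta2\big(\nabla U(x)+\nabla U(x')\big),$$
followed by the refreshment $v\leftarrow\eta v+\sqrt{1-\eta^2}\,\xi$, with $\xi$ standard Gaussian. The case $K=1$, $\eta=e^{-\gamma\delta}$ is the usual splitting scheme (OBABO) of the underdamped Langevin diffusion with friction $\gamma$. We call it the *Langevin splitting* with parameters $(\delta,\gamma)$.

The rest of this section presents the results informally, and Section 2 states them. The proofs are in Appendix A for the Gaussian case and in Appendix B for the general one.

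### 1.1 Gaussian target distributions

Gouraud, Le Bris, Majka and Monmarché [9] optimized gHMC over Gaussian targets. With a friction of order $\sqrt m$, the Langevin splitting converges at the ballistic rate $\delta\sqrt m$ per gradient, while full refreshment only gives $\delta m/\sqrt L$. Their formula for the invariant law shows that the bias in total variation is of order
$$\sigma=L\delta^2\sqrt d .$$
Accuracy $\varepsilon$ therefore costs, up to logarithms,
$$\sqrt\kappa\;d^{1/4}\,\varepsilon^{-1/2}\quad\text{gradient evaluations.}\tag{1}$$
Proposition 1 gives a finite-time lower bound of this order for all $(\delta,K,\eta)$.

### 1.2 The general strongly convex smooth case

Both features of (1) are lost in the general results of [9]. The rate there is $\delta m/\sqrt L$, and the cost grows like $\sqrt d$ even when $\nabla^2U$ is Lipschitz.

In continuous time, the rate $\sqrt m$ was proved by Cao, Lu and Wang [4] in $L^2$ and by Lu [13] in relative entropy. How to carry it over to numerical schemes is a question raised in [9], and [3] describes it as open for general strongly log-concave targets. For the Langevin splitting itself, the closest result is due to Bou-Rabee [3]. It assumes an $L_H$-Lipschitz Hessian and gives a cost $\tilde O(\sqrt{\kappa d}+\sqrt{L_H}(d/m)^{3/4})$ at fixed accuracy. The scaling $d^{1/4}$ was obtained in [20] for a variant of unadjusted HMC, without acceleration and with a Hessian that is Lipschitz in Frobenius norm.

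Our main result, Theorem 2, is that **the Gaussian cost (1) holds for the whole class** when $d\ge(2\kappa/\varepsilon)^C$.

1. With the Gaussian tuning and an initial density bounded by $e^{d^c}$ relative to $\pi$, the Langevin splitting reaches accuracy $\varepsilon$ on bounded Lipschitz observables at cost (1), up to logarithms.
2. After adding a strongly damped burn-in and a short final stage, which use the same scheme, this cost gives accuracy $\varepsilon$ in total variation from a deterministic start.

With the Gaussian lower bound, this determines the worst-case complexity of gHMC with constant parameters in high dimension (Corollary 3). The non-acceleration results of [2] concern fixed parameters and cold starts. They do not apply here, since our weakly damped run starts from a warm law.

Other algorithms have been designed for this class. A randomized midpoint method costs $\tilde O(\kappa^{5/6}d^{1/3}\varepsilon^{-2/3})$ [1, 13], and exact simulation of the diffusion costs $\tilde O(\kappa^{2/3}d^{1/3})$ [7]. Proximal and smoothed constructions reach $\tilde O(\kappa^{7/6}d^{1/6}+\sqrt\kappa d^{1/4})$ and $\tilde O(\kappa d^{1/5})$ [5, 6], and $d^{o(1)}$ queries suffice for $\kappa=2$ [16]. So (1) is not a record for query complexity. It is the sharp cost of the standard sampler, which in high dimension and at fixed accuracy is lower than the bounds of [1, 7].

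### 1.3 Method

Take $L=1$. When $\delta\approx d^{-1/4}$, the scheme deviates from the diffusion by $\sigma$ per unit of time, and it has to run for a time $\sqrt\kappa$. Adding up these deviations destroys the acceleration, so we identify them instead.

If $(x_k)$ is a Verlet trajectory, then $y_k=x_k-\frac{\delta^2}{12}\nabla U(x_k)$ follows Numerov's fourth-order method for an inverse Moreau envelope of $U$. This is an exact form of the classical Takahashi–Imada–Rowlands correction [11]. The new potential is again $m$-strongly convex, so Lu's theorem applies to it.

The main work is to show that the remaining error is smaller by a power of $\delta$. Weak backward error analysis [12, 18] does this using higher derivatives of $U$, which we do not have. We use two substitutes. The noise gives the backward functions slightly more regularity than the order-$\sigma$ terms require, with dimension-free bounds (Section B.2). Invariance of the Gibbs measure then lets us move short time shifts from the rough coefficients onto these functions (Section B.3).

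## 2 Results

Throughout, $C$ and $c$ are positive universal constants. The initial velocity is standard Gaussian and independent of $x_0$. A run of $n$ transitions is counted as $nK$ gradient evaluations.

**Assumption 1.** $U\in\mathcal C^2(\mathbb R^d)$ and $mI_d\le\nabla^2U\le LI_d$, with $0<m\le L$.

We say that $(\delta,K,\eta,n)$ is *$\varepsilon$-accurate for $U$* if $|\mathbb Ef(x_n)-\pi f|\le\varepsilon$ whenever $\mathrm{Law}(x_0)\le2\pi$, $\|f\|_\infty\le1$ and $\mathrm{Lip}(f)\le\sqrt L$.

### 2.1 The Gaussian case

**Proposition 1.** *Let $d\ge2$, $\varepsilon\le c$ and $U(x)=\frac m2x_1^2+\frac L2\sum_{i\ge2}x_i^2$. If $(\delta,K,\eta,n)$ is $\varepsilon$-accurate for $U$, then $nK\ge c\sqrt\kappa\,d^{1/4}\varepsilon^{-1/2}$.*

### 2.2 Complexity in the general case

**Theorem 2.** *There are $C,c>0$ such that the following holds under Assumption 1. Let $\varepsilon\in(0,1/2]$, $d\ge(2\kappa/\varepsilon)^C$, and*
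$$\delta=\frac{\sqrt\varepsilon}{\sqrt L\,d^{1/4}\ln^2d},\qquad n=\Big\lceil\frac{\ln^2d}{\delta\sqrt m}\Big\rceil=\Big\lceil\sqrt\kappa\,d^{1/4}\varepsilon^{-1/2}\ln^4d\Big\rceil .$$

1. *If $\mathrm{Law}(x_0)\le e^{d^c}\pi$, the Langevin splitting with parameters $(\delta,\sqrt m)$ satisfies, for all bounded Lipschitz $f$,*
$$|\mathbb Ef(x_n)-\pi f|\le\varepsilon\Big(\|f\|_\infty+d^{-1/50}\,\frac{\mathrm{Lip}(f)}{\sqrt L}\Big).$$
2. *Start within distance $\sqrt{d/m}$ of the minimizer of $U$. Run the Langevin splitting in three stages, drawing a new velocity at the start of each:*
   - *$n$ steps with parameters $(\sqrt\kappa\,\delta,\,2\sqrt L)$;*
   - *$n$ steps with parameters $(\delta,\sqrt m)$;*
   - *$J=\lceil1/(\delta\sqrt L)\rceil$ steps of size $\delta$, with friction $1/(j\delta)$ when $j$ steps remain.*

   *Then the law of the final position is within $\varepsilon$ of $\pi$ in total variation.*

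The three stages use at most $3n$ steps. Combining Proposition 1 with the first part of Theorem 2 gives the following.

**Corollary 3.** *Let $\mathrm{Cost}(d,\kappa,\varepsilon)$ be the least $nK$ such that some $(\delta,K,\eta,n)$ is $\varepsilon$-accurate for all $U$ satisfying Assumption 1. For $\varepsilon\le c$ and $d\ge(\kappa/\varepsilon)^C$,*
$$c\,\sqrt\kappa\,d^{1/4}\varepsilon^{-1/2}\ \le\ \mathrm{Cost}(d,\kappa,\varepsilon)\ \le\ C\sqrt\kappa\,d^{1/4}\varepsilon^{-1/2}\ln^4d .$$

*Remark.* Appending independent Gaussian coordinates does not affect the other coordinates of the chain. Hence the cost is $\tilde O(\sqrt\kappa d^{1/4}\varepsilon^{-1/2})+\mathrm{poly}(\kappa/\varepsilon)$ in every dimension. The exponent $C$ given by our proof is large, and we have not tried to reduce it. Theorem 2 concerns a finite run: it asserts neither a Wasserstein contraction nor a bound on the invariant law of the weakly damped chain.

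### 2.3 The modified diffusion

From now on $L=1$, which is a rescaling. In the general case we also assume that $\delta$ is below a small universal constant. Set $a=\delta^2/12$, $\sigma=\delta^2\sqrt d$, $s_0=\delta^4/d^2$ and
$$U^\sharp(y)=\max_x\Big\{U(x)-\frac{|x-y|^2}{2a}\Big\},\qquad V_s=U^\sharp*\mathrm N(0,sI_d),\qquad V=V_{s_0}.$$
The maximizer solves $y=x-a\nabla U(x)$, and there
$$U^\sharp(y)=U(x)-\tfrac a2|\nabla U(x)|^2,\qquad\nabla U^\sharp(y)=\nabla U(x).\tag{2}$$
Thus $\nabla^2U^\sharp(y)=(I_d-a\nabla^2U(x))^{-1}\nabla^2U(x)$, and $mI_d\le\nabla^2V_s\le2I_d$. Write
$$F=\nabla V,\quad G=\nabla^2V,\quad X(y)=y+aF(y),\quad H(y,p)=V(y)+\tfrac12|p|^2,\quad\mu\propto e^{-H}.$$
Let $\nabla^*Z=Z\cdot\nabla H-\operatorname{div}Z$ be the adjoint of $\nabla$ in $L^2(\mu)$. Set $\mathcal N=\nabla^*\nabla$, $\mathcal N_p=\nabla_p^*\nabla_p$ and $\mathcal L=p\cdot\nabla_y-F\cdot\nabla_p$.

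The *modified diffusion* is the process with generator
$$\mathcal L-\gamma\mathcal N_p+b\cdot\nabla_p-\sqrt\delta\,\mathcal N,\qquad b(y,p)=2\gamma a\,G(y)\tau(p).\tag{3}$$
Here $\tau$ is a smooth truncation with $|\tau|\le2\sqrt d$ and $|p-\tau(p)|\le(|p|-\sqrt d)_+$, so that $|b|\le\gamma\sigma$. The first two terms generate the Langevin diffusion for $V$, and the third corrects its friction. The last is a small noise that preserves $\mu$ and controls the Fisher information.

**Theorem 4.** *Under Assumption 1 with $L=1$, consider the Langevin splitting with parameters $(\delta,\gamma)$, where $\gamma\le2$. Let $T=n\delta$. Let $\Lambda\ge2$ be an upper bound on $1/\gamma$, $T$, $\sigma$ and $\ln(1/\delta)$, and suppose that $\mathrm{Law}(x_0)\le e^\Lambda\pi$.*

*There is an initial law $h_0\mu$ with $\ln\|h_0\|_{L^2(\mu)}\le\Lambda+C\sigma^2$ such that the law $\nu_T$ of the modified diffusion at time $T$ satisfies, for all bounded Lipschitz $f$,*
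$$|\mathbb Ef(x_n)-\nu_T(f\circ X)|\le\Lambda^C\delta^{1/10}\big(\|f\|_\infty+\mathrm{Lip}(f)\big).$$

The parameter $\sigma$ need not be small here. This is what allows the longer step of the burn-in.

## A Proof in the Gaussian case

*Proof of Proposition 1.* A coordinate with curvature $\lambda$ evolves as $x_n=Ax_0+Z$, where $Z$ is a centered Gaussian variable independent of $x_0$. The Verlet step preserves $v^2+\lambda(1-\delta^2\lambda/4)x^2$. For $\delta^2\lambda<4$ the corresponding Gaussian law is therefore invariant, so
$$\lambda(1-\delta^2\lambda/4)\operatorname{Var}Z=1-A^2 .\tag{4}$$
Both sides are polynomials in $\delta$, so (4) holds for all $\delta$.

Let $\Sigma=A^2+\lambda\operatorname{Var}Z$. Starting from $\pi$ and testing $\cos(\sqrt\lambda x)$ gives $|e^{-\Sigma/2}-e^{-1/2}|\le\varepsilon$. Starting from $(1+\sin(\sqrt\lambda x))\pi$ and testing $\sin(\sqrt\lambda x)$ gives $e^{-(1+\Sigma)/2}|\sinh A|\le\varepsilon$. Hence $|A|\le1/2$ for every coordinate.

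For $\lambda=1$, (4) now gives $\delta<2$ and $\Sigma\ge1+3\delta^2/16$. Start from $\pi$ and test the function $(\sum_{i\ge2}x_i^2)^{1/2}-\sqrt{d-1}$, clipped to $[-1,1]$. It does not decrease when $x$ is multiplied by $\sqrt\Sigma$. Where its absolute value is at most $1/2$, a set of $\pi$-measure at least $c$, it increases by at least $c\min(1,\delta^2\sqrt d)$. Thus $\delta^2\sqrt d\le C\varepsilon$.

For $\lambda=m$, start the coordinate from its invariant law. Each Verlet step moves it by at most $2\delta$ in $L^2$, while $\mathbb E|x_n-x_0|^2\ge(1-A)^2/m\ge\kappa/4$. Hence $nK\delta\ge\sqrt\kappa/4$, and the bound on $\delta$ concludes. ∎

## B Proofs in the general case

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, $|\cdot|_{op}$ for the operator norm, $\|Y\|=\sup|Y|$, and $\|\cdot\|_q$ for the norm of $L^q(\mu)$. Remainders in Jacobian matrices are measured in operator norm. With $\Lambda$ as in Theorem 4, $A\lesssim B$ means $A\le\Lambda^CB$. In particular $\ell:=\ln(d/\delta)\lesssim1$. By approximation, observables $f$ are taken smooth with bounded derivatives.

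### B.1 Change of variables

Let $\tilde U(x)=\min_y\{V(y)+|x-y|^2/(2a)\}$. It is smooth, its Hessian lies between $0$ and $2I_d$, and $\nabla\tilde U\circ X=F$. Since $|V-U^\sharp|\le\delta^4$ and $|F-\nabla U^\sharp|\le2\delta^2$, (2) gives
$$\|\nabla\tilde U-\nabla U\|\le C\delta^2,\qquad U\circ X=V+\tfrac a2|F|^2+O\big(\delta^4(1+|F|^2)\big).\tag{5}$$
With frictions $\gamma_i\le1/\delta$, $\eta_i=e^{-\gamma_i\delta}$ and $\eta_0=0$, the positions of the Langevin splitting solve
$$x_{i+1}-x_i=\eta_i(x_i-x_{i-1})-\tfrac{1+\eta_i}2\delta^2\nabla U(x_i)+\delta\sqrt{1-\eta_i^2}\,\xi_i .\tag{6}$$
By (5), the relative entropy between the position sequences for $U$ and for $\tilde U$ is at most $C\delta^6(1+\sum_i(\gamma_i\delta)^{-1})$. Their total variation distance is thus at most $C\delta^2\sqrt{1+T/\min_i\gamma_i}$, which is negligible in all our bounds. **Until the end of Section B.4, the chain and $\Phi$ use $\tilde U$.**

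Let $\varphi_t=(y_t,p_t)$ be the Hamiltonian flow of $H$. It preserves $\mu$, and $D\varphi_t=I+O(t)$ for $|t|\le1$. Write $F_t=F(y_t)$, $G_t=G(y_t)$ and $X_t=X(y_t)$, so that
$$\dot F_t=(Gp)\circ\varphi_t,\qquad\ddot F_t=(\nabla^3V[p,p]-GF)\circ\varphi_t .$$
Define
$$\chi^+=\Big(X_0,\ \frac{X_\delta-X_0}\delta+\frac\delta2F_0\Big),\qquad\chi^-=\Big(X_0,\ \frac{X_0-X_{-\delta}}\delta-\frac\delta2F_0\Big).$$
Since $\nabla\tilde U(X_t)=F_t$, we have the exact identity
$$\Phi\circ\chi^+=\chi^-\circ\varphi_\delta .\tag{7}$$

Let $\theta$ be the signed measure on $[0,\delta]$ defined by
$$\int g\,d\theta=\int_0^\delta\Big(1-\frac t\delta\Big)\big(g(t)-g(0)\big)dt-\frac\delta{12}\big(g(\delta)-g(0)\big).$$
Its total variation is $O(\delta)$, and its moments of orders $0,1,2$ are $0,a,0$. From $\ddot y=-F$ we get $\chi^\pm=(X(y),\,p-\zeta^\pm)$ with $\zeta^\pm=\pm\int F_{\pm t}\,\theta(dt)$. The values of the moments, together with $\nabla_py_t=tI+O(t^3)$, give
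$$\begin{aligned}\zeta^\pm&=aGp+\int\!\!\int_0^t(\dot F_{\pm r}-\dot F_0)\,dr\,\theta(dt),\\ \nabla_p\zeta^\pm&=aG+\int t\,(G_{\pm t}-G_0)\,\theta(dt)+O(\delta^4),\\ \zeta^+-\zeta^-&=\int\!\!\int_{-t}^t(t-|r|)(\ddot F_r-\ddot F_0)\,dr\,\theta(dt).\end{aligned}\tag{8}$$
Moreover $|\zeta^\pm|\le C\delta^2|\nabla H|$, $\nabla_p\zeta^\pm=O(\delta^2)$ and $D\chi^\pm=I+O(\delta)$. In particular $\chi^\pm$ are diffeomorphisms.

**Lemma 5.** *Let $\bar\mu=\pi\otimes\mathrm N(0,I_d)$, and let $\varrho$ be the density with respect to $\mu$ of the image of $\bar\mu$ by $(\chi^\pm)^{-1}$. Then $\mu(\varrho^2)$ and $\mu(\varrho^{-1})$ are at most $e^{C\sigma^2}$. In particular $\mu|\varrho-1|\le C\sigma$.*

*Proof.* By (5) and the expansion of $\ln\det$, we have $\varrho=e^\psi/\mu(e^\psi)$ with
$$\psi=\tfrac a2\big(|F|^2-\mu|F|^2\big)-\nabla^*(aF,0)+\nabla^*(0,\zeta^\pm)+O\big(\delta^4(d+|\nabla H|^2)\big).$$

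For the first term we follow Maurey [14]. Since $0\le G\le2I_d$,
$$V(y)+V(y')-2V\Big(\frac{y+y'}2\Big)\ge\frac18|F(y)-F(y')|^2\ge\lambda|F(y)|^2-\frac\lambda{1-8\lambda}|F(y')|^2$$
for $|\lambda|\le1/16$. The Prékopa–Leindler inequality then gives $\mu(e^{\lambda|F|^2})\,\mu(e^{-\lambda|F|^2/(1-8\lambda)})\le1$. By Jensen's inequality and $\mu|F|^2=\mu(\Delta V)\le2d$,
$$\ln\mu\big(e^{\lambda(|F|^2-\mu|F|^2)}\big)\le32\lambda^2d .$$
This also shows that $\|\nabla H\|_q\le C\sqrt{qd}$ for $q\ge2$, and that $\mu(e^{C\delta^4|\nabla H|^2})\le e^{C'\sigma^2}$.

Next let $Z$ be $(aF,0)$ or $(0,\zeta^\pm)$, multiplied by a number in $[-16,16]$. Its Jacobian is block triangular with diagonal blocks $O(\delta^2)$. The change of variables $z\mapsto z+Z(z)$ gives
$$1=\mu\big(e^{H(z)-H(z+Z)}\det(I+DZ)\big)\ge\mu\big(e^{-\nabla^*Z-|Z|^2-C\sigma^2}\big).$$
Since $|Z|^2\le C\delta^4|\nabla H|^2$, Hölder's inequality yields $\mu(e^{q\psi})\le e^{C\sigma^2}$ for $|q|\le2$. We conclude using $1/\mu(e^\psi)\le\mu(e^{-\psi})$. ∎

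### B.2 Regularity of the backward functions

The next lemma is a coupling by change of measure, in the spirit of [8, 15].

**Lemma 6.** *Let $\Pi$ be the operator of $j\ge2$ successive transitions, for a potential with $2$-Lipschitz gradient and frictions in $[\gamma,2\gamma]$. Suppose that $t=j\delta\le2$ and $\gamma t\le4$. For any bounded $Y$ with values in a Euclidean space,*
$$t\|\nabla_x\Pi Y\|+\|\nabla_v\Pi Y\|\le C(\gamma t)^{-1/2}\|Y\| .$$

*Proof.* The state at step $i$ is in bijection with $(x_i,x_{i+1})$. Given initial states $z,z'$, let $r=|x-x'|+t|v-v'|$. Let $(q_i)$ be the cubic polynomial with
$$q_0=x_0'-x_0,\qquad q_1=x_1'-x_1,\qquad q_j=q_{j+1}=0 .$$
Since $|q_1-q_0|\le Cr/j$, its differences of order $k\le2$ are $O(r/j^k)$ on $[0,j+1]$.

Therefore $x_i+q_i$ solves (6) from $z'$ with $\xi_i$ replaced by $\xi_i+c_i$, where $c_i$ depends only on $x_i$ and $|c_i|\le Cr/(j^2\delta\sqrt{\gamma\delta})$. Both chains are in the same state at step $j$, and $\sum|c_i|^2\le Cr^2/(\gamma t^3)$. For scalar $Y$, Girsanov's formula and the Cauchy–Schwarz inequality give
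$$|\Pi Y(z')-\Pi Y(z)|^2\le\big(e^{Cr^2/(\gamma t^3)}-1\big)\,\Pi(Y^2)(z).$$
Let $z'\to z$, and then sum over the components of $Y$. ∎

Let $P_j$ be the transition operator used when $j$ steps remain. Set $u_0(x,v)=f(x)$ and $u_j=P_ju_{j-1}$. We measure fractional regularity by the seminorm
$$[B]=\inf_{B'}\big\{\|B-B'\|+\sqrt\delta\,\|\nabla B'\|\big\}.$$

**Lemma 7.** *One can write $\nabla_vu_j=w_j+e_j$ with the following bounds.*

*(a) In the setting of Theorem 4, suppose $\|f\|+\|\nabla f\|\le1$ and let $t_j=\min(1,(j+1)\delta)$. Then*
$$\|\nabla u_j\|\le C\gamma^{-1/2},\qquad\|e_j\|\lesssim\delta^2/t_j,\qquad\|\nabla w_j\|\lesssim t_j^{-1/2},\qquad[\nabla w_j]\lesssim\delta^{1/10}/t_j .$$

*(b) Suppose that $P_j$ has friction $1/(j\delta)$ and $\|f\|\le1$. Then, for $4\le j\le2/\delta$,*
$$\|e_j\|\le C\delta^2,\qquad\|w_j\|+\|\nabla_vw_j\|+j\delta\|\nabla_xw_j\|\le C .$$

*Proof.* Differentiating one transition, with damping $\eta$, gives
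$$\begin{aligned}\nabla_xu_j&=P_j\nabla_xu_{j-1}+O\big(\delta^2\|\nabla_xu_{j-1}\|+\delta\|\nabla_vu_{j-1}\|\big),\\ \nabla_vu_j&=P_j\big(\eta\nabla_vu_{j-1}+\delta\nabla_xu_{j-1}\big)+O\big(\delta^2\|\nabla_vu_{j-1}\|\big).\end{aligned}\tag{9}$$
Iterate $k$ times and write $\Pi_i=P_j\cdots P_{j-i+1}$. This gives
$$\nabla_vu_j=\sum_{i=0}^k\Pi_iY_i,\qquad|Y_k|\le|\nabla_vu_{j-k}|+k\delta|\nabla_xu_{j-k}| .$$
For $i<k$, the function $Y_i$ combines the two remainders of (9) at index $j-i$, with coefficients in $[0,i\delta]$ and $[0,1]$ respectively. Let $e_j$ be the sum of the terms with $i\le1$, and $w_j$ the sum of the others.

(a) The bound on $\nabla u_j$ follows from (9) if $j\delta\le1$, and from Lemma 6 otherwise. Take $k=\min(j,\lfloor1/\delta\rfloor)$. Then $\|Y_i\|\lesssim(i+1)\delta^2$ for $i<k$, and $\|Y_k\|\lesssim k\delta$ because $\nabla_vu_0=0$. This bounds $e_j$. The other two bounds follow by summation from
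$$\|\nabla P^iY\|\lesssim t^{-3/2}\|Y\|,\qquad[\nabla P^iY]\lesssim\delta^{1/10}t^{-2}\|Y\|,\qquad t=i\delta\in[2\delta,1].$$
The first of these is Lemma 6, and it implies the second when $t\le4\delta^{1/5}$. For larger $t$, let $l=\lceil\delta^{-4/5}\rceil$ and $B'=P^l\nabla P^{i-l}Y$. By (9) and Lemma 6,
$$\|\nabla P^iY-B'\|\lesssim l\delta\,t^{-3/2}\|Y\|,\qquad\|\nabla B'\|\lesssim(l\delta)^{-3/2}t^{-3/2}\|Y\| .$$
Hence $[\nabla P^iY]\lesssim\delta^{1/5}t^{-3/2}\|Y\|$, which suffices.

(b) Lemma 6, applied to $\max(2,\lfloor j/2\rfloor)$ transitions, gives $j\delta\|\nabla_xu_j\|+\|\nabla_vu_j\|\le C$ for $j\ge2$. Take $k=\lfloor j/2\rfloor$. Then $\|Y_i\|\le C(i+1)\delta^2$ for $i<k$, and $\|Y_k\|\le C$. It remains to apply Lemma 6 to each term, with $\gamma t=i/j$, and to sum. ∎

### B.3 Averaging along the Hamiltonian flow

The field $\ddot F_0$ contains third derivatives of $V$ and may be very large. We write it as the divergence of a well-controlled matrix field. Bounds on the derivatives of smoothed potentials are also central to [5].

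**Lemma 8.** *There are a symmetric matrix field $M$ and a vector field $R$ such that $\ddot F_0=\operatorname{div}_yM-MF+R$ and, for $q\ge2$,*
$$\big\||M|_{op}\big\|_q\le Cq\ell^2,\qquad\|R\|_q\le Cq^2\ell^2\sqrt d .$$

*Proof.* The heat equation gives $V=V_1-\frac12\int_{s_0}^1\Delta V_s\,ds$. The identity therefore holds with
$$S=-\tfrac12\int_{s_0}^1\nabla^4V_s\,ds,\qquad M=S[p,p],\qquad R=\nabla^3V_1[p,p]+(M-G)F .$$
With $G^\sharp=\nabla^2U^\sharp(y+\sqrt s\,\xi)$, we have $\nabla^4V_s=s^{-1}\mathbb E[G^\sharp\otimes(\xi\xi^T-I_d)]$. Bessel's inequality gives $|\nabla^4V_s[w]|\le C|w|/s$ for every vector $w$. For matrices $A,B$,
$$\Big|\sum(\nabla^4V_s)_{ijkl}A_{ik}B_{jl}\Big|=\frac1s\Big|\mathbb E\big[A\xi\cdot G^\sharp B\xi-\operatorname{tr}(A^TG^\sharp B)\big]\Big|\le\frac4s|A||B| .$$
By symmetry, $S$ thus has operator norm at most $C\ell$ for every splitting of its indices into two nonempty groups.

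For matrices $B_k$ of size $d_1\times d_2$, [19, Theorem 1.5] implies
$$\Big(\mathbb E\Big|\sum\xi_kB_k\Big|_{op}^q\Big)^{1/q}\le C\sqrt{q+\ln(d_1+d_2)}\,\max\Big(\Big|\sum B_kB_k^T\Big|_{op},\Big|\sum B_k^TB_k\Big|_{op}\Big)^{1/2}.$$
Applied twice, this bounds the $L^q$ norm of $|S[p,p']|_{op}$ by $C(q+\ln d)\ell$, where $p'$ is an independent copy of $p$.

The Maurey–Pisier inequality [17] states that $\|\Psi(p)-\mathbb E\Psi\|_{L^q}\le2\|D\Psi(p)p'\|_{L^q}$ for smooth $\Psi$ with values in a normed space. The mean of $M$ in $p$ is $G-\nabla^2V_1$, so the bound on $M$ follows.

Finally, $\nabla^3V_1=\mathbb E[G^\sharp\otimes\xi]$ and $\nabla\Delta V_1=\mathbb E[G^\sharp\xi]$ have norm at most $2\sqrt d$. Gaussian hypercontractivity [10] gives $\|\nabla^3V_1[p,p]\|_q\le Cq\sqrt d$, and the bound on $R$ follows. ∎

Write $A=\mathcal O(r)$ if $\|A\|_q\le(q\Lambda)^Cr$ for all $q\ge2$. This property is preserved by composition with $\varphi_t$. If $\nu=h\mu$ is a probability law with $\ln\|h\|_2\lesssim1$, it implies $\nu(|A|^2)\lesssim r^2$. Indeed, $\nu(|A|^2)\le\|A\|_{2q}^2\|h\|_2^{2/q}$, and we may take $q=2+\ln\|h\|_2$.

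**Lemma 9.** *Let $\nu=h\mu$ with $\ln\|h\|_2\lesssim1$, let $\mathcal I=\mu(|\nabla h|^2/h)$, and let $|t|\le\delta$. For $A=\mathcal O(r)$, a bounded $B$ and a bounded Lipschitz vector field $w$,*
$$|\nu((A\circ\varphi_t-A)\cdot B)|\lesssim r\big([B]+\sqrt{\delta\mathcal I}\,\|B\|\big),\tag{10}$$
$$\delta^2|\nu((\ddot F_t-\ddot F_0)\cdot w)|\lesssim[\nabla w]+\sqrt{\delta(1+\mathcal I)}\,\big(\|w\|+\|\nabla w\|\big).\tag{11}$$

*Proof.* Write $g^t=g\circ\varphi_{-t}$. Integration by parts gives $\mu(g\,\mathcal Lg')=\mu(\nabla_pg\cdot\nabla_yg'-\nabla_yg\cdot\nabla_pg')$. Differentiating $\mu(g\cdot g^t)$ in $t$ therefore shows that
$$\|g^t-g\|_2^2\le C|t|\,\|\nabla g\|_2^2\tag{12}$$
for $g$ with values in any Euclidean space.

Suppose first that $B$ is Lipschitz, and let $g=\sqrt h$. By invariance of $\mu$,
$$\nu((A\circ\varphi_t-A)\cdot B)=\mu\big(g^tA\cdot((gB)^t-gB)\big)+\mu\big(gA\cdot B\,(g^t-g)\big).$$
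By (12), this is $\lesssim r\sqrt\delta(\|\nabla B\|+\sqrt{\mathcal I}\|B\|)$ in absolute value. For a general $B$, apply this to $B'$ and bound the contribution of $B-B'$ directly. This proves (10).

Lemma 8 and an integration by parts give
$$\nu(\ddot F_t\cdot w)=\mu\big(h^t(R\cdot w^t-M:\nabla_yw^t)\big)-\mu(\nabla_yh^t\cdot Mw^t).\tag{13}$$
The last term is $\lesssim\sqrt{\mathcal I}\|w\|$, because $|M|_{op}=\mathcal O(1)$. Also $|\nabla_y(w^t)-(\nabla_yw)^t|\le C\delta\|\nabla w\|$ and $M=\mathcal O(\sqrt d)$. Up to an error $\lesssim\delta\sqrt d\|\nabla w\|$, the first term is thus
$$\nu\big((R\circ\varphi_t)\cdot w-(M\circ\varphi_t):\nabla_yw\big).$$
Now apply (10) with $r=\sqrt d$, and use $\delta^2\sqrt d\lesssim1$. ∎

### B.4 Weak error

*Proof of Theorem 4.* Assume that $\|f\|+\|\nabla f\|\le1$. Let $h_0\mu$ be the law of $(\chi^+)^{-1}(x_0,v_0)$. Then $h_0\le e^\Lambda\varrho$, and Lemma 5 bounds $\|h_0\|_2$.

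Let $\nu_t=h_t\mu$ be the law of the modified diffusion and $\mathcal I_t$ its Fisher information. Absorbing the drift $b$ into the dissipation of $\gamma\mathcal N_p$ gives
$$\frac d{dt}\mu(h_t^2)\le\gamma\sigma^2\mu(h_t^2),\qquad\frac d{dt}\mu(h_t\ln h_t)\le\gamma\sigma^2-\sqrt\delta\,\mathcal I_t .$$
Hence
$$\sup_{t\le T}\ln\|h_t\|_2\lesssim1,\qquad\int_0^T\delta\,\mathcal I_t\,dt\lesssim\sqrt\delta .\tag{14}$$
We have $\mathbb Ef(x_n)=\nu_0(u_n\circ\chi^+)$ and $\nu_T(f\circ X)=\nu_T(u_0\circ\chi^+)$. So we must bound the sum over $0\le j<n$ of
$$D_j=\nu_{T-j\delta}(u_j\circ\chi^+)-\nu_{T-(j+1)\delta}(u_{j+1}\circ\chi^+).$$

**An interpolation.** Fix $j$. For $s\in[0,\delta]$, let $O_s=e^{-\gamma(\delta-s)\mathcal N_v}$ be the Ornstein–Uhlenbeck operator in the velocity, so that $O_0$ is the refreshment. Set
$$\zeta=(1-\tfrac s\delta)\zeta^-+\tfrac s\delta\zeta^+,\qquad\chi_s=(X,\,p-\zeta),\qquad\Psi_s=(O_su_j)\circ\chi_s\circ\varphi_{\delta-s}.$$
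By (7), $\Psi_0=u_{j+1}\circ\chi^+$ and $\Psi_\delta=u_j\circ\chi^+$. Thus $D_j=\int_0^\delta\frac d{ds}\nu_t(\Psi_s)\,ds$, where $t=T-(j+1)\delta+s$.

Let $\nu=h\mu$ be the image of $\nu_t$ by $\varphi_{\delta-s}$. Its Fisher information is at most $C\mathcal I_t$. Put
$$w=(\nabla_vO_su_j)\circ\chi_s,\qquad W=(\nabla_v^2O_su_j)\circ\chi_s .$$
The chain rule gives $\nabla_pw=W(I-\nabla_p\zeta)$, hence
$$(\mathcal N_vO_su_j)\circ\chi_s=\nabla_p^*w-\zeta\cdot w-\operatorname{tr}(W\nabla_p\zeta).$$

We now differentiate $\nu_t(\Psi_s)$ using (3).

- The term $\mathcal L\Psi_s$ cancels with the derivative of $\varphi_{\delta-s}$.
- The Jacobians of $\chi_s$ and $\varphi_{\delta-s}$ are $I+O(\delta)$. So $\nu_t(\mathcal N_p\Psi_s)=\mu(\nabla_ph_t\cdot\nabla_p\Psi_s)$ differs from $\nu(\nabla_p^*w)=\mu(\nabla_ph\cdot w)$ by $\lesssim\delta\sqrt{\mathcal I_t}$.
- We have $\sqrt\delta\,|\nu_t(\mathcal N\Psi_s)|=\sqrt\delta\,|\mu(\nabla h_t\cdot\nabla\Psi_s)|\lesssim\sqrt{\delta\mathcal I_t}$.

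Up to an error $\lesssim\sqrt{\delta\mathcal I_t}$, the derivative is therefore
$$\nu\big((b\circ\varphi_{s-\delta})\cdot w\big)-\gamma\,\nu(\zeta\cdot w)-\gamma\,\nu\big(\operatorname{tr}(W\nabla_p\zeta)\big)-\frac1\delta\,\nu\big((\zeta^+-\zeta^-)\cdot w\big).\tag{15}$$

**The rough part.** By Lemma 7, $\nabla_vO_su_j=e^{-\gamma(\delta-s)}O_s(w_j+e_j)$. Gaussian integration by parts and Bessel's inequality give $\|\nabla_vO_se_j\|\le C\|e_j\|/\sqrt{\gamma(\delta-s)}$. Also $\zeta^\pm=\mathcal O(\sigma)$ and $|\nabla_p\zeta|\le C\sigma$. The contribution of $e_j$ to the integral of (15) is thus $\lesssim\|e_j\|\lesssim\delta^2/t_j$.

**The regular part.** Let $w,W$ now denote the parts that come from $w_j$. The bounds of Lemma 7(a) are preserved by $O_s$ and by composition with $\chi_s$. Since $D\chi_s=I+O(\delta)$,
$$\|w\|+\|\nabla w\|+\|W\|\lesssim t_j^{-1/2},\qquad[\nabla w]+[W]\lesssim\delta^{1/10}/t_j .$$
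Write $\simeq$ for equality up to an error $\lesssim\delta^{1/10}/t_j+\sqrt{\delta(1+\mathcal I_t)/t_j}$.

By (11) and the third line of (8), the last term of (15) is $\simeq0$. For the other three, use (10), the first two lines of (8), and $b-2\gamma aGp=\mathcal O(\delta^2)$:
$$\nu((b\circ\varphi_{s-\delta})\cdot w)\simeq2\gamma a\,\nu(Gp\cdot w),\qquad\nu(\zeta\cdot w)\simeq a\,\nu(Gp\cdot w),$$
$$\nu(\operatorname{tr}(W\nabla_p\zeta))\simeq a\,\nu(\operatorname{tr}(WG))\simeq a\,\nu(\operatorname{div}_p(Gw)).$$
Finally,
$$a\,\nu(\operatorname{div}_p(Gw))=a\,\nu(Gp\cdot w)-a\,\mu(\nabla_ph\cdot Gw)\simeq a\,\nu(Gp\cdot w).$$
The three terms cancel, so (15) is $\simeq0$.

Since $\delta\sum_{j<n}1/t_j\lesssim1$, the Cauchy–Schwarz inequality and (14) give $\sum_j|D_j|\lesssim\delta^{1/10}+\delta^{1/4}$. ∎

The same computation at equilibrium handles the third stage.

**Proposition 10.** *If the third stage of Theorem 2 starts from $x_0\sim\pi$, its output is within $C\sigma\ell^3$ of $\pi$ in total variation.*

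*Proof.* Let $\|f\|\le1$ and $D_j=\mu(u_j\circ\chi^+)-\mu(u_{j+1}\circ\chi^+)$. By Lemma 5, it suffices to bound $\sum_{j<J}|D_j|$.

For $j\le3$, (7) gives $\mu(u_{j+1}\circ\chi^+)=\mu((O_0u_j)\circ\chi^-)$. The refreshment preserves $\bar\mu$, so Lemma 5 yields $|D_j|\le C\sigma$.

For $j\ge4$, use the interpolation above with $\gamma=1/(j\delta)$. Since $\mu(\mathcal L\Psi_s)=\mu(\nabla_p^*w)=0$, the derivative of $\mu(\Psi_s)$ is exactly (15) with $\nu=\mu$ and $b=0$. By Lemma 7(b), the contribution of $e_j$ to $D_j$ is at most $C\sigma\delta^2$.

For the part coming from $w_j$, the two terms with a factor $\gamma$ are at most $C\gamma\sigma$. By (8), (13) and Lemma 8, the last term is at most
$$C\sigma\ell^2(\|w\|+\|\nabla w\|)\le C\sigma\ell^2/(j\delta).$$
Thus $|D_j|\le C\sigma\ell^2/j$, and we sum over $j$. ∎

### B.5 Proof of Theorem 2

Here $m=1/\kappa$ and $\sigma=\varepsilon/\ln^4d$. We first fix $c$ small in terms of the exponent in Theorem 4. We then take $C$ large in the condition $d\ge(2\kappa/\varepsilon)^C$, so that any fixed power of $\kappa\varepsilon^{-1}\ln d$ is at most a small power of $d$.

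We use the following case of [13, Theorem 2.3]. *Let $V$ be smooth and $m$-strongly convex, with bounded derivatives of all orders at least two. Then its Langevin semigroup $Q_t$ with friction $\sqrt m$ satisfies*
$$\mathrm{KL}(\nu Q_t\,|\,\mu)\le Ce^{-c\sqrt m\,t}\,\mathrm{KL}(\nu\,|\,\mu).\tag{16}$$

**Warm start.** Let $\gamma=\sqrt m$ and $T=n\delta$, so that $\ln^2d\le\gamma T\le2\ln^2d$. Apply Theorem 4 with $\Lambda=d^c$. It remains to compare $\nu_T(f\circ X)$ with $\pi f$, which we do in four steps.

- Let $\nu_t^0$ be the law of the modified diffusion with $b$ removed. By Girsanov's theorem and Pinsker's inequality, $\nu_T^0$ is within $C\sigma\sqrt{\gamma T}$ of $\nu_T$ in total variation.
- Let $g_t=Q_{T-t}(f\circ X)$. The first bound of Lemma 7(a) holds for any potential with $2$-Lipschitz gradient. Letting the step size tend to zero gives $\|\nabla g_t\|\lesssim\|f\|+\|\nabla f\|$. Moreover $\frac d{dt}\nu_t^0(g_t)=-\sqrt\delta\,\nu_t^0(\mathcal Ng_t)$, and (14) also holds for $\nu^0$. Hence
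$$|(\nu_T^0-\nu_0Q_T)(f\circ X)|\lesssim\delta^{1/4}(\|f\|+\|\nabla f\|).$$
- We have $\mathrm{KL}(\nu_0|\mu)\le2\ln\|h_0\|_2\le Cd^c$. By (16), $\nu_0Q_T$ is within $1/d$ of $\mu$ in total variation.
- By Lemma 5, $|\mu(f\circ X)-\pi f|\le C\sigma\|f\|$.

Since $\delta^{1/10}\le d^{-1/40}$ and $c$ is small, these bounds add up to
$$|\mathbb Ef(x_n)-\pi f|\le\frac{C\varepsilon}{\ln^3d}\|f\|+d^{-1/45}\big(\|f\|+\|\nabla f\|\big).\tag{17}$$
This proves the first part.

**Burn-in.** Let $\delta_0=\sqrt\kappa\,\delta$. The Jacobian of a transition of the first stage is
$$I+\delta_0\begin{pmatrix}0&I_d\\-\beta&-2I_d\end{pmatrix}+O(\delta_0^2),$$
where $\beta$ is symmetric and $mI_d\le\beta\le I_d$. As in [9], use the squared norm $|x|^2+x\cdot v+|v|^2$. Its derivative along the displayed block matrix is
$$-x\cdot\beta x-2v\cdot\beta x-3|v|^2\le-\tfrac m2|x|^2-|v|^2 .$$
Since $\delta_0/m$ is small, a synchronous coupling contracts by a factor $1-cm\delta_0$ at each step. We have $mn\delta_0\ge\ln^2d$, and the mean squared distance to the minimizer under $\pi$ is at most $d/m$. After the first stage, the chain is therefore within $1/d$, in expectation, of a copy started from $\pi$.

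Apply Theorem 4 to this copy, with step $\delta_0$ and $\Lambda_0=2\kappa\ln^2d$. Let $\nu'$ be the image by $X$ of the position law of the corresponding modified diffusion at the final time. The output law of the first stage agrees with $\nu'$, on any $g$, up to $d^{-1/45}(\|g\|+\|\nabla g\|)$.

By (14), Lemma 5 and two applications of the Cauchy–Schwarz inequality, every Borel set $A$ satisfies
$$\nu'(A)\le e^{\Lambda_0^C}\pi(A)^{1/4}\le e^{d^c/8}\pi(A)^{1/4}.$$
Take $A=\{d\nu'/d\pi>e^{d^c}/2\}$. Markov's inequality gives $\nu'(A)\le2e^{-d^c/8}$. Conditioning on the complement of $A$ shows that $\nu'$ is within $1/d$, in total variation, of a law $\nu''\le e^{d^c}\pi$.

**Conclusion.** Let $\|f\|\le1$. Let $f_3(x)$ be the expectation of $f$ at the output of the third stage started from $x$. Let $f_2(x)$ be the expectation of $f_3$ at the output of the second stage started from $x$. Both are bounded by $1$, and Lemma 6 gives $\|\nabla f_3\|\le C$ and $\|\nabla f_2\|\le C\kappa^{1/4}$.

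The expectation of $f$ at the final output is therefore within $C\kappa^{1/4}d^{-1/45}$ of $\nu''(f_2)$. By (17) and Proposition 10,
$$|\nu''(f_2)-\pi f_3|\le C\Big(\frac\varepsilon{\ln^3d}+d^{-1/45}\Big),\qquad|\pi f_3-\pi f|\le\frac{C\varepsilon}{\ln d}.$$
Under the condition on $d$, the three errors add up to at most $\varepsilon$, uniformly in $f$. ∎
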